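\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\sA}{\mathscr{A}}

\begin{document}

\title{Torsion homology of arithmetic groups in large weight, below the rational rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be an arithmetic subgroup of a $\Q$-simple group of $\Q$-rank $r$, and let $M$ be a $\Gamma$-stable lattice in an irreducible representation of dimension $n$ whose highest weight has size $k$. The logarithm of the order of $H_j(\Gamma,M)_{\tors}$ is expected to be $o(kn)$ in all degrees but at most one. We prove this for every $j<r$, with the uniform bound $O(n\log k)$, and we obtain the same bound for mapping class groups below the genus. For Chevalley groups, in a range of degrees which is slightly smaller in types $A$ and $C$, we remove the logarithm and prove an asymptotic formula along any ray of weights $m\lambda$. Its leading coefficient is a continuous function of $m\in\widehat{\Z}$.
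\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Torsion homology in the weight aspect}

The work of Bergeron and Venkatesh \cite{BV} showed that the homology of an arithmetic group can contain an enormous amount of torsion, and the work of Scholze \cite{Sc} showed that this torsion carries Galois representations. There are two natural ways to let it grow: one can shrink the group, or one can fix the group and increase the weight of the coefficients. The second was first studied by Marshall and M\"uller \cite{MM}. For certain closed arithmetic hyperbolic $3$-manifolds, with coefficients in $\Sym^{2k}$, they found torsion of logarithmic size $\asymp k^2$ in one degree and $O(k\log k)$ in the others. M\"uller and Pfaff \cite{MP} proved the corresponding growth of the total torsion for families of cocompact lattices in $\mathrm{SO}(p,q)$, with $pq$ odd, and in $\SL_3(\R)$. Here too a single degree is expected to account for it. Their tool, analytic torsion, sees only an alternating sum over all degrees. In this article we bound the torsion in each individual degree below the rational rank, for every isotropic $\Q$-simple group.

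Let $\GG$ be a connected semisimple group which is almost simple over $\Q$. Let $r$ be its $\Q$-rank, and let $\Gamma\subset\GG(\Q)$ be an arithmetic subgroup. For a nontrivial irreducible representation $V$ of $\GG$ over $\Q$, put
\[
n=\dim_\Q V,\qquad k=2+\max|\lambda|,
\]
where $\lambda$ runs over the highest weights of $V\otimes\CC$ and $|\cdot|$ is a fixed Weyl-invariant Euclidean norm. For the usual lattices $M\subset V$, Hadamard's inequality gives $\log|H_j(\Gamma,M)_{\tors}|\ll kn$, and this is the order of growth found in \cite{MM,MP}. Let $X$ be the symmetric space of $\GG(\R)$, and let $\delta(\GG)$ be the difference between the absolute ranks of $\GG(\R)$ and of a maximal compact subgroup. The following is the analogue in the weight aspect of the vanishing half of the Bergeron--Venkatesh conjecture. It extends to arbitrary $\GG$ the expectation just described.

\medskip
\textbf{Conjecture 1.1.1.} \emph{As the highest weight tends to infinity along a ray, $\log|H_j(\Gamma,M)_{\tors}|=o(kn)$, unless $\delta(\GG)=1$ and $j=\frac12(\dim X-1)$.}
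\medskip

Our first theorem proves this for $j<r$. It saves almost a full power of $k$, and it is uniform in both the representation and the lattice.

\medskip
\textbf{Theorem 1.1.2.} \emph{There is a constant $C=C(\GG,\Gamma)$ such that for every $V$ as above, every $\Gamma$-stable lattice $M\subset V$ and every $j<r$,
\[
\log|H_j(\Gamma,M)_{\tors}|\le Cn\log k.
\]}

For a subgroup of finite index in $\SL_d(\Z)$ this covers the degrees $j\le d-2$. We do not assume that $\Gamma$ is a congruence subgroup, or that the weight is regular or strongly acyclic. In fact the argument applies to some groups which are not arithmetic.

\medskip
\textbf{Theorem 1.1.3.} \emph{Let $\Gamma$ have finite index in the mapping class group of a closed oriented surface of genus $g\geq1$, and let it act on representations of $\GG=\mathrm{Sp}_{2g}$ in the usual way. Then the bound of Theorem 1.1.2 holds for all $j<g$.}
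\medskip

Here is how these statements relate to earlier work.
\begin{itemize}
\item Pfaff and Raimbault \cite{PR} treat principal congruence subgroups of Bianchi groups with coefficients in $\Sym^m$, where $r=1$. They obtain the bound $O(m\log m)$ in homological degree $0$. In degree $1$ they obtain a lower bound $\gg m^2$ when the level is large. So the range $j<r$ in Theorem 1.1.2 cannot be enlarged in general. For $0<j<r$ we are not aware of an earlier general bound $o(kn)$.
\item Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} prove that torsion growth vanishes for $j<r$ in the \emph{level} aspect, with trivial coefficients. From them we take the strategy of using the Tits building to reduce to unipotent subgroups. Proposition 2.1.1 below is an instance of the algebraic form of this strategy due to Li, L\"oh, Moraschini, Sauer and Uschold \cite{LLMSU}.
\item For other recent work on non-uniform lattices, by analytic torsion, see \cite{MR,Be}. Computations and conjectures in the level aspect are in \cite{AGMY}.
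\item We prove nothing in degrees $j\ge r$. In particular our theorems are empty for the cocompact groups of \cite{MP}.
\end{itemize}

The proof of Theorem 1.1.2 runs as follows. In degrees below $r$, the homology of $\Gamma$ can be computed from a complex with a fixed finite filtration whose graded pieces have the form $u-1:M\to M$, with $u$ unipotent. In the level aspect such a piece is a union of long circles, which can be shortened by an integral homotopy equivalence. Nothing like this is possible here, since $u-1$ may vanish on $M/pM$. We use instead a \emph{rational} homotopy, which contracts all but $O(n/k)$ dimensions and has norm and denominator $\exp O(k\log k)$. A denominator of this size in all $n$ dimensions would give a bound worse than the trivial one. The main point (Theorem 3.1.2) is that it only costs something in the dimensions which are \emph{not} contracted. The contracted part contributes no more than the torsion of the graded pieces, and we bound that by comparing $u$ with an opposite unipotent element.

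\subsection{An asymptotic formula for Chevalley groups}

Now let $\GG$ be a simply connected almost simple Chevalley group over $\Z$ of rank $r\ge2$, and let $\Gamma$ have finite index in $\GG(\Z)$. A lattice $M\subset V$ is \emph{admissible} if it is a representation of the group scheme $\GG$. Put
\[
s=\begin{cases}r-2&\text{in type }A_r,\\ r-1&\text{in type }C_r\text{ (including }B_2),\\ r&\text{in all other types.}\end{cases}
\]

\textbf{Theorem 1.2.1.} \emph{For $j<s$ we have $\log|H_j(\Gamma,M)_{\tors}|\ll n$, uniformly in $V$ and in the admissible lattice $M\subset V$.}
\medskip

Along a ray one can say much more. Fix a nonzero dominant weight $\lambda$. Let $M_m$ be the dual Weyl module over $\Z$ of highest weight $m\lambda$, that is, the module of global sections of the corresponding line bundle on the flag scheme \cite[II.2, II.8]{Ja}.

\medskip
\textbf{Theorem 1.2.2.} \emph{For each $j<s$ there is a continuous function $\kappa_j:\widehat{\Z}\to\R_{\ge0}$ such that, as $m\to\infty$,
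\[
\log|H_j(\Gamma,M_m)_{\tors}|=\bigl(\kappa_j(m)+o(1)\bigr)\rank M_m.
\]}

Thus the normalized torsion converges whenever $m$ tends to infinity and converges $p$-adically for every $p$. Some dependence on congruences is natural. For instance, if a central element of $\Gamma$ acts on $M_m$ by $(-1)^m$, then the homology is killed by $2$ for odd $m$. The next result shows that $n$ is the correct order of magnitude. It also shows that Theorem 1.1.2 is sharp up to the logarithm.

\medskip
\textbf{Theorem 1.2.3.} \emph{Let $\Gamma\subset\GG(\Z)$ be the principal congruence subgroup of odd prime level $p$. For $j<r$ and $M$ admissible,
\[
\log|H_j(\Gamma,M)_{\tors}|\ge\Bigl(1-\frac2p\Bigr)n\log p-O(n/k).
\]
In particular the functions $\kappa_j$ of this group are everywhere positive.}

\subsection{Notation and terminology}

Whenever representations of $\GG$ occur, we assume that $r\ge1$ and that $\Gamma$ comes with a homomorphism to $\GG(\Q)$ whose image is arithmetic. This includes the situation of Theorem 1.1.3. Implied constants may depend on $\GG$, on $\Gamma$, and on finitely many auxiliary choices made in terms of them. They never depend on $V$ or $M$. A quantity is \emph{moderate} if it is at most $\exp O(k\log k)$.

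The irreducible constituents of $V\otimes\CC$ are Galois conjugate, and their number is bounded by the degree of a splitting field of $\GG$. So each of their highest weights satisfies $|\lambda|\asymp k$, and $n\le k^{O(1)}$ by Weyl's dimension formula.

Given a homomorphism $\varphi:\SL_2\to\GG$ over $\Q$, we write $e$, $f$ and $H=ef-fe$ for the operators on $V$ given by the standard basis of $\mathfrak{sl}_2$. In a constituent $\Sym^\nu$, the operator $ef$ acts on the line of weight $2x-\nu$, for $0\le x\le\nu$, by the scalar
\begin{equation}\label{ef}
x(\nu+1-x).
\end{equation}
In particular $V=\ker e\oplus fV=\ker f\oplus eV$, and $efV=eV$. Complexes are graded homologically. Some elementary facts about abelian groups are collected in Appendix A.

\section{Background}

\subsection{Resolutions built from Koszul complexes}

We resolve by right modules. If $A\subset\Gamma$ is free abelian with basis $a_1,\dots,a_t$, let $K(A)$ be the Koszul complex of the elements $a_i-1$ over $\Z[\Gamma]$. It is a finite free resolution of $\Z[A\backslash\Gamma]$, and $K(A)\otimes_\Gamma M$ is the Koszul complex of the operators $a_i-1$ on $M$.

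Let $\sA$ be a set of such based subgroups. An \emph{$\sA$-complex} is a complex of $\Z[\Gamma]$-modules with a finite filtration whose graded pieces are of the form $K(A)[i]$, with $A\in\sA$ and $i\ge0$.

\medskip
\textbf{Proposition 2.1.1.} \emph{Let $\Gamma$ be of type $FP_\infty$, and let $q\ge1$. Suppose that $\Gamma$ acts on a nonempty $(q-2)$-connected simplicial complex $\Delta$ with finitely many orbits of simplices, and that stabilizers fix their simplices pointwise. Suppose that each orbit contains a simplex $\sigma$ for which there is a chain
\[
A=\Gamma_0\lhd\Gamma_1\lhd\dots\lhd\Gamma_t=\mathrm{Stab}_\Gamma(\sigma)
\]
of groups of type $FP_\infty$, with $A\in\sA$. Then there are an $\sA$-complex $F$ and finitely many cycles $y_i\in F_{q-1}$ such that
\[
H_j(\Gamma,M)\simeq H_j(F\otimes_\Gamma M)/Y_j
\]
for every $\Gamma$-module $M$ and every $j<q$. Here $Y_j=0$ for $j<q-1$, and $Y_{q-1}$ is generated by the cycles $y_i\otimes v$ with $v\in M$.}
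\medskip

\emph{Proof.} Call a morphism in the derived category \emph{$a$-connected} if its cone has no homology in degrees $\le a$. Call a complex $P$ \emph{good} if for every $a$ it receives an $a$-connected morphism from an $\sA$-complex. Nonnegative shifts of good complexes are good.

Good complexes are closed under extensions. Indeed, let $P'\to P\to P''$ be an exact triangle with $P'$ and $P''$ good. Choose an $a$-connected morphism $F''\to P''$. Then choose a $b$-connected morphism $F'\to P'$, where $b$ exceeds both $a$ and the top degree of $F''$. Since $F''$ is a bounded complex of free modules, the composite $F''[-1]\to P'$ lifts to a chain map $F''[-1]\to F'$. Its cone is an $\sA$-complex, and the resulting morphism from this cone to $P$ is $a$-connected by the five lemma. By truncating, we see that any complex in nonnegative degrees whose terms are good is itself good.

The modules $\Z[A\backslash\Gamma]$ with $A\in\sA$ are good. In a chain as in the statement, $\Gamma_{i+1}/\Gamma_i$ is of type $FP_\infty$ \cite[Proposition 2.7]{Bi}. Inducing a free resolution of finite type for this quotient gives a resolution of $\Z[\Gamma_{i+1}\backslash\Gamma]$ by finite sums of copies of $\Z[\Gamma_i\backslash\Gamma]$. By induction on $i$, the terms of the chain complex of $\Delta$ are good. Hence that complex is good, and we obtain an $\sA$-complex $F$ with a $(q-1)$-connected map $F\to\Z$.

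Lift this map to a free resolution of $\Z$ of finite type. The cone of the lift consists of finitely generated free modules and is exact in degrees $<q$, so its homology in degree $q$ is finitely generated. That homology is the kernel of the map induced by $F\to\Z$ on $H_{q-1}$. Let the cycles $y_i$ represent generators of it, and adjoin to $F$ free generators in degree $q$ with boundaries $y_i$. In degrees $\le q$ the new complex is the beginning of a free resolution of $\Z$, and the assertion follows. $\square$

\subsection{Weight multiplicities}

\textbf{Proposition 2.2.1.} \emph{i. Fix a nontrivial homomorphism $\varphi:\SL_2\to\GG$ over $\Q$. The number $\dim\ker e$ of irreducible constituents of $V|_{\SL_2}$ is $O(n/k)$.}

\emph{ii. Suppose $\GG$ is absolutely almost simple, and fix $\varphi:\SL_2\times\SL_2\to\GG$ with finite kernel. The number of irreducible constituents of $V|_{\SL_2\times\SL_2}$ is $O(n/k^2)$.}
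\medskip

\emph{Proof.} It suffices to treat one constituent $V_\lambda$ of $V\otimes\CC$. Let $S$ be the diagonal torus of the source of $\varphi$, and let $w$ be the number of distinct weights of $S$ on $V_\lambda$.

By the Borel--Weil theorem, the Cartan product $V_\lambda\times V_\lambda\to V_{2\lambda}$ is multiplication of sections on an integral variety, so it has no zero divisors. Let $W\subset V_\lambda$ be a weight space of $S$. Multiplying $W$ by $w$ vectors of distinct weights gives $w$ independent subspaces of $V_{2\lambda}$, each of dimension $\dim W$. By Weyl's formula,
\[
w\dim W\le\dim V_{2\lambda}\le2^{|\Phi^+|}\dim V_\lambda,
\]
where $\Phi^+$ is the set of positive roots. The number of constituents is the sum of the dimensions of two weight spaces in case i, and of four in case ii. So it is enough to show that $w\gg|\lambda|$ and $w\gg|\lambda|^2$, respectively.

In case i, the Galois group permutes the simple factors of $\GG_\CC$ transitively, so $\varphi$ has a nontrivial component in each. The dominant conjugate of its cocharacter therefore pairs positively with every fundamental weight. Thus $V_\lambda$ contains some $\Sym^\nu$ with $\nu\gg|\lambda|$, and $w>\nu$.

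In case ii, the Weyl group acts irreducibly on the real span of the roots. By compactness, the convex hull of the orbit of $\lambda$ contains a ball about $0$ of radius $\gg|\lambda|$. Every point of this hull which is congruent to $\lambda$ modulo the root lattice is a weight. These points have $\gg|\lambda|^2$ distinct restrictions to the two-dimensional torus $S$. $\square$

\subsection{Norms on lattices}

Fix a maximal compact subgroup of $\GG(\CC)$. Give $V\otimes\CC$ a Hermitian norm invariant under it, scaled so that the shortest nonzero vectors of $M$ have norm $1$. A fixed element of the Lie algebra has operator norm $O(k)$. By the Cartan decomposition, a fixed element of $\GG(\CC)$ has operator norm $\exp O(k)$.

\medskip
\textbf{Proposition 2.3.1.} \emph{Every $\Gamma$-stable lattice $M\subset V$ is generated by vectors of moderate norm.}
\medskip

\emph{Proof.} The one-parameter unipotent $\Q$-subgroups of $\GG$ generate a nontrivial closed $\Q$-subgroup. It is normalized by the Zariski-dense group $\GG(\Q)$, so it equals $\GG$. Hence $\GG=U_1\cdots U_t$ for some finite sequence of such subgroups \cite[Proposition 2.2]{Bo}. Choose $u_i\ne1$ in the intersection of $U_i(\Q)$ with the image of $\Gamma$.

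Let $v\in M$ have norm $1$. The map
\[
(a_1,\dots,a_t)\mapsto u_1^{a_1}\cdots u_t^{a_t}v
\]
is polynomial, of degree at most $N=O(k)$ in each variable. Its values span $V$, since $V$ is irreducible. So the values at integers $0\le a_i\le N$ already span $V$, and these lie in $M$. Their norms are moderate, because $u^a=\sum_{i\le N}(a\log u)^i/i!$ and $\|a\log u\|\ll k^2$. Choose a basis of $V$ among them. Then $M$ is generated by its points in the closed parallelepiped on this basis, and these have moderate norm because $n\le k^{O(1)}$. $\square$

\section{Torsion in filtered complexes}

\subsection{Partial contractions}

\textbf{Definition 3.1.1.} \emph{Let $(C,d)$ be a bounded complex of finitely generated free abelian groups. A} partial contraction \emph{of $C$ is an endomorphism $h$ of $C\otimes\Q$ of degree one such that $h^2=0$ and $hdh=h$. Its} defect \emph{is the rank of $\pi=1-dh-hd$. A} denominator \emph{of $h$ is an integer $D\ge1$ with $DhC\subset C$.}
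\medskip

The maps $hd$ and $dh$ are orthogonal idempotents. So $\pi$ is an idempotent chain map, and $\pi h=h\pi=0$.

Now suppose that $C=C^1\oplus\dots\oplus C^\ell$ as graded groups, and that each $F_iC=C^1\oplus\dots\oplus C^i$ is a subcomplex. Write $d=d_0+d'$, where $d_0$ preserves each $C^i$ and $d'F_iC\subset F_{i-1}C$. Let $h$ be the direct sum of partial contractions of the complexes $(C^i,d_0)$. Let $\rho$ be its total defect and $D$ a denominator. Fix a degree $j$ and a subgroup $Y$ of the $j$-cycles of $(C,d)$, and put
\[
T=\bigl(H_j(C,d)/Y\bigr)_{\tors},\qquad T^i=H_j(C^i,d_0)_{\tors}.
\]

\textbf{Theorem 3.1.2.} \emph{Suppose that $C\otimes\R$ has a norm in which the nonzero elements of $C$ have norm at least $1$. Let $B\ge2$ be an upper bound for $\rank C$, $D$, $\|d_0\|$, $\|d'\|$ and $\|h\|$. Suppose that $C_{j+1}$ and $Y$ are generated by elements of norm at most $B$. Then $\rank H_j(C,d)\le\rho$, and for every integer $Q\ge1$,
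\[
\log|Q^\ell T|\le\sum_{i=1}^\ell\log|QT^i|+O(\rho\log B),
\]
where the implied constant depends only on $\ell$.}
\medskip

Only the case $Q=1$ is needed for the upper bounds. The general case is used for Theorem 1.2.2.

\subsection{Proof of the estimate}

The first step is the usual homological perturbation argument, carried out over $\Q$. The other two steps keep track of the lattices. Throughout, $\pi=1-d_0h-hd_0$.

\paragraph*{Step One: an acyclic subcomplex.}
Let $E$ and $S$ be the images of $h$ and $\pi$ on $C\otimes\Q$. Then $\ker\pi=E\oplus d_0E$, and $hd_0$ is the identity on $E$. The map $\psi=1+d'h$ is an automorphism, with inverse $\sum_{i<\ell}(-d'h)^i$. It is the identity on $E$ and on $S$, and $\psi(d_0v)=dv$ for $v\in E$. Therefore
\[
P=\pi\psi^{-1}
\]
is a projection onto $S$ with kernel $E\oplus dE$, and this kernel is an acyclic subcomplex of $(C\otimes\Q,d)$. This proves the bound on the rank. From the formula for $P$ we also see that $D^\ell P$ preserves $C$, that $\|P\|\le B^{O(1)}$, and that $P-\pi$ strictly lowers the filtration.

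Put $A=C\cap\ker P$. This is a subcomplex with finite homology groups. There is an exact sequence
\[
H_j(A)\to T\to\overline T,\qquad \overline T=\bigl(P(C_j)/P(dC_{j+1}+Y)\bigr)_{\tors}.
\]
Indeed, if a cycle $z$ satisfies $Pz=P(dc+y)$, then $z-dc-y$ is a cycle of $A$. The lattice $D^\ell P(C_j)\subset C$ has rank at most $\rho$. Its subgroup $D^\ell P(dC_{j+1}+Y)$ is generated by vectors of norm at most $B^{O(1)}$. So $\log|\overline T|=O(\rho\log B)$ by Proposition A.3, and Proposition A.1 gives
\begin{equation}\label{stepone}
\log|Q^\ell T|\le\log|Q^\ell H_j(A)|+O(\rho\log B).
\end{equation}

\paragraph*{Step Two: the graded pieces of $A$.}
Filter $A$ by the subcomplexes $A\cap F_iC$, and regard $\mathrm{gr}_iA$ as a subcomplex of $(C^i,d_0)$. Since $P-\pi$ lowers the filtration, $\mathrm{gr}_iA$ is contained in $A^i=C^i\cap\ker\pi$. We claim that
\begin{equation}\label{index}
[A^i:\mathrm{gr}_iA]\le D^{\ell\rho}.
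\end{equation}
Let $L=S\cap F_{i-1}C$, a lattice of rank at most $\rho$. For $a\in A^i$ we have $Pa=(P-\pi)a\in D^{-\ell}L$. If in fact $Pa\in L$, then $a-Pa$ lies in $A\cap F_iC$ and has image $a$ in $C^i$. Thus $\mathrm{gr}_iA$ contains the kernel of a homomorphism $A^i\to D^{-\ell}L/L$, which proves (\ref{index}).

\paragraph*{Step Three: comparison with $T^i$.}
The map $Dh$ preserves $A^i$, and there it is a homotopy between $D$ and $0$. So $H_j(A^i)$ is killed by $D$, and we have maps of finite groups
\[
H_j(\mathrm{gr}_iA)\to H_j(A^i)\to T^i.
\]
The first kernel is a quotient of $H_{j+1}(A^i/\mathrm{gr}_iA)$, so it has order at most $D^{\ell\rho}$. The second kernel is a quotient of $H_{j+1}(C^i/A^i)$. As $C^i/A^i$ is free of rank at most $\rho$, this kernel has at most $\rho$ generators, and hence order at most $D^\rho$. By Proposition A.1,
\[
|QH_j(\mathrm{gr}_iA)|\le D^{(\ell+1)\rho}|QT^i|.
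\]
The same proposition, applied to the long exact sequences of the filtration, gives $|Q^\ell H_j(A)|\le\prod_i|QH_j(\mathrm{gr}_iA)|$. Together with (\ref{stepone}) this proves Theorem 3.1.2. $\square$

\section{The general upper bound}

\subsection{A single unipotent element}

Fix a nontrivial homomorphism $\varphi:\SL_2\to\GG$ over $\Q$ and an integer $c\ge1$. Put $u=\exp(ce)$ and $\bar u=\exp(cf)$. In this subsection $M\subset V$ is any lattice stable under $u$ and $\bar u$. It need not be stable under $e$ or $f$.

\medskip
\textbf{Proposition 4.1.1.} \emph{i. We have $\log|(M/(u-1)M)_{\tors}|\ll n\log k$.}

\emph{ii. The complex $u-1:M\to M$ has a partial contraction $h$ with moderate norm and a moderate denominator. It is a noncommutative polynomial in $e$ and $f$ with rational coefficients. On each irreducible constituent of $V|_{\SL_2}$, the idempotent $\pi$ has rank one in each of the two degrees.}
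\medskip

Let $N=O(k)$ be the largest eigenvalue of $H$, so that $e^{N+1}=f^{N+1}=0$. Let $\Z\langle e,f\rangle$ be the subring of $\mathrm{End}(V)$ generated by $e$ and $f$. We need to know that this ring almost preserves $M$.

\medskip
\textbf{Lemma 4.1.2.} \emph{If $D_1=(c^NN!)^3$, then $D_1zM\subset M$ for every $z\in\Z\langle e,f\rangle$.}
\medskip

\emph{Proof.} Take $v\in M$ and $v^*\in\mathrm{Hom}(M,\Z)$, and let $\xi\in\Q[\SL_2]$ be the matrix coefficient $\gamma\mapsto v^*(\varphi(\gamma)v)$. Define $\mu:\mathbf A^3\to\SL_2$ by
\[
\mu(a,b,a')=\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\b&1\end{pmatrix}\begin{pmatrix}1&a'\\0&1\end{pmatrix}.
\]
The polynomial $\xi\circ\mu$ has degree at most $N$ in each variable and takes integer values on $(c\Z)^3$. Expanding it in binomial coefficients shows that $D_1\xi\circ\mu$ has integer coefficients.

For every prime $p$, the map $\mu$ is dominant over $\F_p$ and $\F_p[\SL_2]$ is a domain. So pullback by $\mu$ is injective modulo $p$. It follows that $D_1\xi\in\Z[\SL_2]$. The left-invariant derivations given by $e$ and $f$ preserve $\Z[\SL_2]$. Applying a word in them to $D_1\xi$ and evaluating at the identity gives $D_1v^*(zv)\in\Z$. $\square$

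\medskip
\emph{Proof of Proposition 4.1.1.} Write $u-1=ew$, where $w=\sum_{i\ge0}c^{i+1}e^i/(i+1)!$. The operator $w$ commutes with $e$ and is $c$ times a unipotent operator. So $u-1$ has kernel $\ker e$ and image $eV$. The same remarks apply to $\bar u$ and $f$.

For i, let $M_e$ be the image of $M$ in $V/\ker e$, and let $I_e=M\cap eV$. Define $M_f$ and $I_f$ likewise. We have four injective maps between lattices of the same rank,
\[
I_f\longrightarrow M_e\overset{u-1}{\longrightarrow}I_e\longrightarrow M_f\overset{\bar u-1}{\longrightarrow}I_f,
\]
of which the first and third are the natural projections. The torsion subgroup of $M/(u-1)M$ is the cokernel of the second map. Its order is therefore at most the absolute value of the determinant of the composite. Over $\Q$, the second map is $ce$ composed with a unipotent automorphism of $V/\ker e$, and similarly for the fourth. So the determinant is that of $c^2fe$ on $fV$, which is at most $(c(N+1))^{2n}$.

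For ii, let $e^+$ be the operator which vanishes on $\ker f$ and inverts $e:fV\to eV$. Put $h=e^+w^{-1}$, viewed as a map from degree $0$ to degree $1$. Then $h(u-1)h=e^+ee^+w^{-1}=h$. On $\Sym^\nu$ both $h(u-1)$ and $(u-1)h$ have rank $\nu$, which gives the statement about $\pi$. In terms of Bernoulli numbers,
\[
w^{-1}=\sum_{i=0}^NB_ic^{i-1}e^i/i!.
\]

Next we bound the norm. Since $|B_i|\le i!$ and $\|e\|\ll k$, the norm of $w^{-1}$ is moderate. After transporting the norm by a fixed element of $\GG(\CC)$, which changes it by a factor $\exp O(k)$, we may assume that it is $\varphi(\mathrm{SU}_2)$-invariant. Then $f$ is the adjoint of $e$. The nonzero eigenvalues of $ef$ are at least $1$, so $\|e^+\|\le1$. Thus $\|h\|$ is moderate.

It remains to find a denominator. Put $t=(2N+2)!$. The denominator of $B_i$ divides $(i+1)!$, so $ct^2w^{-1}\in\Z\langle e,f\rangle$. Let $\eta_a$ be the projection onto the eigenspace $H=a$. Let $\varepsilon_\nu$ be the projection onto the $\Sym^\nu$-isotypic part, where the Casimir operator $\omega=(H+1)^2+4fe$ acts by $(\nu+1)^2$. Explicitly,
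\[
\eta_a=\prod_{|b|\le N,\ b\ne a}\frac{H-b}{a-b},\qquad
\varepsilon_\nu=\prod_{0\le b\le N,\ b\ne\nu}\frac{\omega-(b+1)^2}{(\nu-b)(\nu+b+2)}.
\]
Hence $t\eta_a$ and $t^2\varepsilon_\nu$ lie in $\Z\langle e,f\rangle$. By (\ref{ef}),
\[
e^+=f\sum_{\nu=1}^N\sum_{x=1}^\nu\frac{\varepsilon_\nu\,\eta_{2x-\nu}}{x(\nu+1-x)}.
\]
So $ct^7h\in\Z\langle e,f\rangle$. By Lemma 4.1.2, the moderate integer $ct^7D_1$ is a denominator of $h$. $\square$

\subsection{Arithmetic groups and mapping class groups}

Let $\sA$ be the set of infinite cyclic subgroups $\langle a\rangle\subset\Gamma$ with the following property: for some $\varphi$ and $c$ as in \S4.1, the element $a$ maps to $u$, and $\bar u$ lies in the image of $\Gamma$. Every unipotent element of $\GG(\Q)$ has a power in that image. So by the Jacobson--Morozov theorem over $\Q$, any element of $\Gamma$ with nontrivial unipotent image has a power which generates a member of $\sA$.

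\medskip
\textbf{Proposition 4.2.1.} \emph{If the hypotheses of Proposition 2.1.1 hold for this $\sA$ and some $q$, then $\log|H_j(\Gamma,M)_{\tors}|\ll n\log k$ for $j<q$.}
\medskip

\emph{Proof.} Fix $F$ and the $y_i$ as in that proposition, together with a splitting of the filtration of $F$ as a graded module. These do not depend on $M$. The complex $C=F\otimes_\Gamma M$ is a sum of a fixed number of copies of $M$, and we give it the maximum of the norms of \S2.3. Its differential is a fixed matrix over $\Z[\Gamma]$, so $d_0$ and $d'$ have norm $\exp O(k)$. By Proposition 2.3.1, $C_{j+1}$ and $Y_j$ have generators of moderate norm.

Each graded piece of $C$ is a shift of a complex treated in Proposition 4.1.1. So Theorem 3.1.2 applies with $B$ moderate and with $\log|T^i|\ll n\log k$. By Proposition 2.2.1.i we have $\rho\ll n/k$. Taking $Q=1$ gives
\[
\log|H_j(\Gamma,M)_{\tors}|\ll n\log k+\frac nk\cdot k\log k.\qquad\square
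\]

\emph{Proof of Theorem 1.1.2.} Let $\Delta$ be the Tits building of $\GG$ over $\Q$. It is $(r-2)$-connected by the Solomon--Tits theorem. The group $\Gamma$ acts on it preserving types, with finitely many orbits of simplices. The stabilizers are the groups $\Gamma\cap\mathbf P(\Q)$, for $\mathbf P$ a proper parabolic $\Q$-subgroup. Like $\Gamma$ itself they are arithmetic, hence of type $FP_\infty$. All of this is in \cite{BS}.

If $\mathbf U$ is the unipotent radical of $\mathbf P$, then $\Gamma\cap\mathbf U(\Q)$ is an infinite, finitely generated, nilpotent normal subgroup of the stabilizer. It contains a member of $\sA$, and all of its subgroups are subnormal and of type $FP_\infty$. So Proposition 4.2.1 applies with $q=r$. $\square$

\medskip
\emph{Proof of Theorem 1.1.3.} Consider the complex whose simplices are the isotopy classes of systems of disjoint simple closed curves with connected complement. It is $(g-2)$-connected \cite[Theorem 1.1]{Ha1}, and $\Gamma$ has finitely many orbits of simplices. Let $\Delta$ be its barycentric subdivision.

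A stabilizer has finite index in the stabilizer of a curve system in the full mapping class group. Up to finite index, it is thus a central extension of the mapping class group of a punctured surface by a free abelian group of Dehn twists. So it is of type $FP_\infty$, as is $\Gamma$ \cite{Ha2}. Its elements which preserve each curve of the system form a normal subgroup of finite index. The center of that subgroup contains a power of the twist about one of the curves. The curve is nonseparating, so this twist has nontrivial unipotent image in $\mathrm{Sp}_{2g}(\Z)$. Hence Proposition 4.2.1 applies with $q=g$. $\square$

\section{Chevalley groups}

We now adopt the notation of \S1.2, and all lattices are admissible. The logarithm in Theorem 1.1.2 enters twice, through the torsion of the graded pieces and through the error term $\rho\log B$. We remove it from both by using two commuting unipotent elements in place of one.

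\subsection{A pair of unipotent elements}

Fix a homomorphism $\varphi:\SL_2\times\SL_2\to\GG$ over $\Z$ whose kernel over $\Q$ is finite, and fix $c\ge1$. Write $e_i,f_i,H_i$ for the operators of the $i$th factor, and put $u_i=\exp(ce_i)$. The lattice $M$ is the sum of its weight spaces. It is stable under the divided powers $e_i^{(b)}$ and $f_i^{(b)}$.

\medskip
\textbf{Proposition 5.1.1.} \emph{Let $K$ be the Koszul complex of $u_1-1$ and $u_2-1$ on $M$, and let $T$ be the torsion subgroup of one of its homology groups.}

\emph{i. The complex $K$ has a partial contraction of defect $O(n/k^2)$, with moderate norm and a moderate denominator.}

\emph{ii. We have $\log|T|\ll n$.}

\emph{iii. For every $\epsilon>0$ there are $Q$ and $k_0$, independent of $V$ and $M$, such that $\log|QT|\le\epsilon n$ whenever $k\ge k_0$.}
\medskip

\emph{Proof of i.} Write the differential as $\partial_1+\partial_2$. Let $h_i$ and $\pi_i$ be the operators of Proposition 4.1.1 for the $i$th factor, acting on $K$ with the usual signs. They are built from $e_i$ and $f_i$, so the operators with index $1$ commute, in the graded sense, with those with index $2$. Put $h=h_1+\pi_1h_2$. Then $h^2=0$, $dh+hd=1-\pi_1\pi_2$ and $h\pi_1\pi_2=0$, so $hdh=h$. The rank of $\pi_1\pi_2$ is four times the number of constituents of $V|_{\SL_2\times\SL_2}$. Now apply Proposition 2.2.1.ii. $\square$

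\medskip
\emph{Proof of ii and iii.} The group $H_2(K)$ is torsion-free. The torsion of $H_1(K)$ is that of the cokernel of $K_2\to K_1$. By transposition, it is isomorphic to the torsion of $H_0$ for the dual lattice, which is again admissible. So it suffices to treat
\[
T=(M/J_u)_{\tors},\qquad J_u=(u_1-1)M+(u_2-1)M.
\]
Put $J=e_1M+e_2M$ and $T'=(M/J)_{\tors}$. The groups $J$ and $J_u$ span the same subspace of $V$. A subscript $p$ will denote the tensor product with $\Z_p$.

\paragraph*{Step One: passage to the Lie algebra.}
Grade $M$ by the eigenvalues of $H_1+H_2$, and filter it accordingly. The operator $u_i-1$ is $ce_i$ plus terms of higher degree. So $\mathrm{gr}(M/J_u)$ is a quotient of $M/cJ$, and it has the same rank. It contains $\mathrm{gr}\,T$. By Proposition A.2,
\begin{equation}\label{divides}
|T|\ \text{ divides }\ c^n|T'|.
\end{equation}
We need a second comparison at each prime $p$. We have
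\[
u_i^{p^2}-1=p^2ce_i\sum_{b\ge0}\frac{(p^2ce_i)^b}{(b+1)!}.
\]
Since $v_p((b+1)!)\le b$, the sum is an automorphism of $M_p$ congruent to $1$ modulo $p$. Hence $J_{u,p}\supset p^2cJ_p$, and $T_p$ is a quotient of the torsion of $M_p/p^2cJ_p$. The latter is an extension of $T'_p$ by a group killed by $p^2c$. By Proposition A.1, for every $Q'\geq 1$,
\begin{equation}\label{local}
|p^2cQ'T_p|\le|Q'T'_p|.
\end{equation}

\paragraph*{Step Two: greatest common divisors.}
Put $\Omega_i=e_if_i$. Decompose $V$ into constituents $\Sym^{\nu_1}\otimes\Sym^{\nu_2}$, and choose in each a basis of weight vectors, indexed by $(x_1,x_2)$ with $0\le x_i\le\nu_i$. On such a basis vector $v$, the operator $\Omega_i$ acts by $a_i=x_i(\nu_i+1-x_i)$. Put $\gamma(v)=\gcd(a_1,a_2)$, with the convention that $\gamma(v)=1$ if $a_1=a_2=0$.

Let $M'\subset M_p$ be a sublattice stable under $\Omega_1$ and $\Omega_2$, whose $\Q_p$-span is spanned by a subset $\Sigma$ of our basis. We claim that
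\begin{equation}\label{gcd}
\mathrm{length}\,\bigl(M'/(\Omega_1M'+\Omega_2M')\bigr)_{\tors}\le\sum_{v\in\Sigma}v_p(\gamma(v)).
\end{equation}
Extend scalars to the ring of integers $\Z_p[\tau]$ of the unramified quadratic extension of $\Q_p$, and put $\Omega=\Omega_1+\tau\Omega_2$. Its eigenvalue $a_1+\tau a_2$ has valuation $\min(v_p(a_1),v_p(a_2))$. By Proposition A.2, it is enough to bound the torsion of $M'/\Omega M'$. This torsion is $I/\Omega M'$, where $I$ is the saturation of $\Omega M'$ in $M'$. It is a quotient of $I/\Omega I$, whose length is the right side of (\ref{gcd}) because $\Omega$ is semisimple. This proves the claim.

Now $\Omega_iM\subset e_iM$ and $\Omega_iV=e_iV$. So $T'$ is a quotient of the torsion of $M/(\Omega_1M+\Omega_2M)$, and (\ref{gcd}) gives $\mathrm{length}\,T'_p\le\sum_vv_p(\gamma(v))$.

By Proposition 2.2.1.i there are $O(n/k)$ basis vectors with $x_1x_2=0$, and each has $\gamma(v)\ll k^2$. For the other vectors, $\gamma(v)$ divides the product of the four numbers $\gcd(y_1,y_2)$ with $y_i\in\{x_i,\nu_i+1-x_i\}$. In one constituent, each of these four pairs $(y_1,y_2)$ runs once over $[1,\nu_1]\times[1,\nu_2]$, and
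\[
\sum_{y_1,y_2}v_p(\gcd(y_1,y_2))=\sum_{a\ge1}\Bigl\lfloor\frac{\nu_1}{p^a}\Bigr\rfloor\Bigl\lfloor\frac{\nu_2}{p^a}\Bigr\rfloor\le\frac{\nu_1\nu_2}{p^2-1}.
\]
Consequently, for every $p_0\ge1$,
\begin{equation}\label{largeprimes}
\sum_{p>p_0}\log|T'_p|\le4n\sum_{p>p_0}\frac{\log p}{p^2-1}+O\Bigl(\frac{n\log k}k\Bigr).
\end{equation}
The series converges. Taking $p_0=1$ and using (\ref{divides}) proves ii.

\paragraph*{Step Three: high powers of a fixed prime.}
Fix $p$ and an integer $L\ge1$. For $b\ge1$ let $z_b=e_1^{(b)}f_1^{(b)}$. This operator preserves $M$, and $bz_bM\subset e_1M$ because $be_1^{(b)}=e_1e_1^{(b-1)}$. Writing $x=x_1$ and $y=\nu_1-x_1$, it acts on our basis vectors by the scalars
\[
\binom xb\binom{y+b}b.
\]
The operators $\Omega_1$, $\Omega_2$ and $z_{p^a}$, for $0\le a<2L$, generate a finite commutative $\Z_p$-algebra, which is a product of local rings. Write $M_p=M'\oplus M''$, where $M'$ is the sum of the local components on which none of these $z_{p^a}$ is invertible. Then $p^{2L}M''\subset J_p$. The span of $M'$ is spanned by the set $\Sigma$ of basis vectors on which all these $z_{p^a}$ have eigenvalue divisible by $p$. This set contains every vector with $x_1=0$. So the surjection
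\[
M'/(\Omega_1M'+\Omega_2M')\ \oplus\ M''/p^{2L}M''\longrightarrow M_p/J_p
\]
is between modules of the same rank. By Proposition A.2 and (\ref{gcd}),
\begin{equation}\label{tail}
\mathrm{length}\,p^{2L}T'_p\le\sum_{v\in\Sigma}v_p(\gamma(v)).
\end{equation}

We show that $\Sigma$ is small. Let $x[a]$ denote the $a$th digit of $x$ in base $p$. By Lucas's theorem, the eigenvalue of $z_{p^a}$ is prime to $p$ exactly when $x[a]\ne0$ and $y[a]\ne p-1$. In that case we call the position $a$ \emph{successful}. Given $\nu_1=x+y$ and the digits of $x$ below position $a$, the sum $x[a]+y[a]$ is determined modulo $p$. We can always choose $x[a]$ and $x[a+1]$ so that $a$ or $a+1$ is successful:
\begin{itemize}
\item If $p$ is odd, at most two values of $x[a]$ fail.
\item If $p=2$ and $x[a]+y[a]$ is odd, take $x[a]=1$.
\item If $p=2$ and $x[a]+y[a]$ is even, the carry out of position $a$ in the sum $x+y$ equals $x[a]$. Choose it so that $x[a+1]+y[a+1]$ is odd, and take $x[a+1]=1$.
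\end{itemize}
So for given $\nu_1$, at most $(p^2-1)^L$ classes of $x$ modulo $p^{2L}$ have no successful position below $2L$. With $\theta=1-p^{-2}$, this gives
\[
|\Sigma|\le\theta^Ln+p^{2L}\dim\ker e_1=\theta^Ln+o(n),
\]
where $o(n)$ refers to $k\to\infty$ with $p$ and $L$ fixed.

If $x_1\ne0$ and $p^a$ divides $\gamma(v)$, then $p^{\lceil a/2\rceil}$ divides $x_1$ or $\nu_1+1-x_1$. This happens for at most $2np^{-a/2}$ basis vectors. The vectors with $x_1=0$ contribute $o(n)$ to (\ref{tail}), as in Step Two. Therefore
\begin{equation}\label{smallprimes}
\mathrm{length}\,p^{2L}T'_p\le\Bigl(L\theta^L+2\sum_{a>L}p^{-a/2}\Bigr)n+o(n).
\end{equation}
The coefficient of $n$ tends to $0$ as $L\to\infty$.

To prove iii, choose $p_0\ge c$ so that the first term on the right of (\ref{largeprimes}) is at most $\epsilon n/3$. Then choose $L$ so that the main terms of (\ref{smallprimes}), weighted by $\log p$ and summed over $p\le p_0$, total at most $\epsilon n/3$. Put $Q=c\prod_{p\le p_0}p^{2L+2}$. Using (\ref{divides}) for $p>p_0$ and (\ref{local}) for $p\le p_0$, we get $\log|QT|\le\frac23\epsilon n+o(n)$. $\square$

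\subsection{The order of magnitude}

The following statement contains Theorem 1.2.1.

\medskip
\textbf{Theorem 5.2.1.} \emph{Let $j<s$, and put $T_j=H_j(\Gamma,M)_{\tors}$. Then $\log|T_j|\ll n$ and $\rank H_j(\Gamma,M)\ll n/k^2$. Moreover, for every $\epsilon>0$ there are $Q$ and $k_0$ such that $\log|QT_j|\le\epsilon n$ whenever $k\ge k_0$.}
\medskip

We first locate the pairs of unipotent elements.

\medskip
\textbf{Lemma 5.2.2.} \emph{There is a set $I$ of $s$ simple roots with the following property. For each $\alpha\in I$ there are two strongly orthogonal positive roots, in both of which $\alpha$ has positive coefficient.}
\medskip

\emph{Proof.} Two orthogonal roots are strongly orthogonal as soon as one of them is long. For the classical types we use Bourbaki's coordinates and the following pairs.
\[
\begin{array}{lll}
\text{type}&\text{simple root }\alpha_i&\text{pair}\\ \hline
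A_r&2\le i\le r-1&\epsilon_1-\epsilon_{r+1},\ \ \epsilon_2-\epsilon_r\\
C_r&2\le i\le r&2\epsilon_1,\ \ 2\epsilon_2\\
B_r\ (r\ge3)&i\le r-1&\epsilon_1\pm\epsilon_{i+1}\\
&i=r&\epsilon_1+\epsilon_2,\ \ \epsilon_3\\
D_r\ (r\ge4)&i\le r-2&\epsilon_1\pm\epsilon_{i+1}\\
&i=r&\epsilon_1+\epsilon_2,\ \ \epsilon_3+\epsilon_4
\end{array}
\]
The case $i=r-1$ in $D_r$ follows by the diagram automorphism.

In an exceptional type, let $\alpha_0$ be the unique simple root which is not orthogonal to the highest root. Deleting it leaves a connected diagram. The highest roots of the full diagram and of the smaller one form a suitable pair for every $\alpha\ne\alpha_0$. In types $E_6$, $E_7$, $E_8$, $F_4$, the root $\alpha_0$ is the first node of a subdiagram of type $D_4$, $D_5$, $D_7$, $B_3$ respectively, and we take the pair $\epsilon_1\pm\epsilon_2$ there. In $G_2$ we take $\alpha_0$ and $\alpha_0+2\alpha'$, where $\alpha'$ is the short simple root. $\square$

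\medskip
\emph{Proof of Theorem 5.2.1.} Let $\Delta$ be the subcomplex of the Tits building spanned by the maximal parabolic $\Q$-subgroups of the types corresponding to $I$. Type-selected subcomplexes of a spherical building are shellable \cite{Bj}. So $\Delta$, which has dimension $s-1$, is $(s-2)$-connected.

Every parabolic $\Q$-subgroup is conjugate under $\GG(\Z)$ to a standard one. Two strongly orthogonal roots define a homomorphism $\SL_2\times\SL_2\to\GG$ over $\Z$. By Lemma 5.2.2, the unipotent radical attached to any simplex of $\Delta$ therefore contains a subgroup $\langle u_1,u_2\rangle\subset\Gamma$ as in \S5.1, for suitable $\varphi$ and $c$. Let $\sA$ be the set of these subgroups. Exactly as in the proof of Theorem 1.1.2, the hypotheses of Proposition 2.1.1 hold with $q=s$.

We now apply Theorem 3.1.2 to $F\otimes_\Gamma M$, as in the proof of Proposition 4.2.1. By Proposition 5.1.1.i, we may take $B$ moderate and $\rho\ll n/k^2$. This gives the bound on the rank, and also
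\[
\log|Q^\ell T_j|\le\sum_{i=1}^\ell\log|QT^i|+O\Bigl(\frac{n\log k}k\Bigr),
\]
where $\ell$ does not depend on $M$. The remaining assertions follow from parts ii and iii of Proposition 5.1.1. $\square$

\subsection{Variation along a ray}

Here we prove Theorem 1.2.2. Put $n_m=\rank M_m$, which is a polynomial in $m$, and put $T_j(m)=H_j(\Gamma,M_m)_{\tors}$. Call a function of $m$ \emph{asymptotically periodic} if it is the sum of a periodic function and a function tending to $0$.

\medskip
\textbf{Lemma 5.3.1.} \emph{For fixed $Q\ge1$ and any $j$, the function $n_m^{-1}\log|H_j(\Gamma,M_m/Q)|$ is asymptotically periodic.}
\medskip

\emph{Proof.} The ring $R=\bigoplus_{m\ge0}M_m$ is the section ring of a globally generated line bundle on a projective $\Z$-scheme, so it is finitely generated. The group $\Gamma$ acts on $R/Q$ by graded ring automorphisms, through the finite group $\GG(\Z/Q)$. By Noether's theorem, $R'=(R/Q)^\Gamma$ is a finitely generated graded $\Z/Q$-algebra and $R/Q$ is finite over it.

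Since $\Gamma$ is of type $FP_\infty$, the graded $R'$-module $H_j(\Gamma,R/Q)$ is finitely generated. By the Hilbert--Serre theorem, applied to each primary part, $\log|H_j(\Gamma,M_m/Q)|$ is a quasi-polynomial for large $m$. It is $O(n_m)$, so its degree is at most that of $n_m$. The lemma follows. $\square$

\medskip
\emph{Proof of Theorem 1.2.2.} Let $b_j(m)$ be the rank of $H_j(\Gamma,M_m)$. The universal coefficient sequence gives
\[
|H_j(\Gamma,M_m/Q)|=Q^{b_j(m)}\,|T_j(m)/Q|\,|T_{j-1}(m)/Q|.
\]
For $j<s$ we have $b_j(m)=o(n_m)$ by Theorem 5.2.1. By Lemma 5.3.1 and induction on $j$, the function $n_m^{-1}\log|T_j(m)/Q|$ is asymptotically periodic.

Now $|T_j(m)|=|T_j(m)/Q|\cdot|QT_j(m)|$. By the last part of Theorem 5.2.1, for every $\epsilon>0$ there is thus a periodic function $\kappa^\epsilon\ge0$ on $\Z$ with
\[
\limsup_{m\to\infty}\bigl|n_m^{-1}\log|T_j(m)|-\kappa^\epsilon(m)\bigr|\le\epsilon.
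\]
By periodicity, $|\kappa^\epsilon-\kappa^{\epsilon'}|\le\epsilon+\epsilon'$ everywhere. Regard the $\kappa^\epsilon$ as locally constant functions on $\widehat\Z$. As $\epsilon\to0$ they converge uniformly, and their limit $\kappa_j$ is continuous and has the required property. $\square$

\subsection{The lower bound}

\emph{Proof of Theorem 1.2.3.} There are $r$ positive roots no two of which add up to a root. In type $A$ take the roots $\epsilon_1-\epsilon_i$. In type $D$ choose them among the $\epsilon_1\pm\epsilon_i$. In the other types the Coxeter number is at least $2r$, and we take one root of each of the $r$ largest heights.

Let $e_0,\dots,e_j$ be Chevalley basis vectors for $j+1$ of these roots. The elements $u_i=\exp(pe_i)$ form a basis of a free abelian subgroup $A\subset\Gamma$. The group $A/pA$ injects into the image of $\Gamma$ in $\GG(\Z/p^2)$, which is an elementary abelian $p$-group. The exterior algebra of such a group injects into its mod $p$ homology. Hence $H_j(A,\F_p)=\bigwedge^j(A/pA)$ injects into $H_j(\Gamma,\F_p)$. Since $\Gamma$ acts trivially on $M/p$, the map $H_j(A,M/p)\to H_j(\Gamma,M/p)$ is injective too.

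The Bockstein map $\beta:H_{j+1}(\Gamma,M/p)\to H_j(\Gamma,M/p)$ factors through the $p$-torsion of $H_j(\Gamma,M)$. We compute it on $A$ using the Koszul complex. As $u_i\equiv1+pe_i$ modulo $p^2$, it is the map
\[
M/p\to(M/p)^{j+1},\qquad v\mapsto(\pm e_iv)_{0\le i\le j}.
\]
By naturality, the rank of $\beta$ is at least the rank of $e_0$ on $M/p$. This in turn is at least the number of eigenvalues of $e_0f_0$ which are prime to $p$, where $f_0$ is the opposite root vector. By (\ref{ef}), a constituent $\Sym^\nu$ supplies at least $(1-2/p)\nu$ of them. So
\[
\dim_{\F_p}H_j(\Gamma,M)[p]\ge(1-2/p)(n-\dim\ker e_0),
\]
and Proposition 2.2.1.i finishes the proof. $\square$

\appendix

\section{Some facts about abelian groups}

\textbf{Proposition A.1.} \emph{If $X'\to X\to X''$ is an exact sequence of finite abelian groups, then $|abX|\le|aX'|\cdot|bX''|$ for all integers $a,b\ge1$.}
\medskip

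\emph{Proof.} The kernel $Z$ of $bX\to bX''$ has index at most $|bX''|$ in $bX$. So $aZ$ has index at most $|bX''|$ in $abX$. Since $Z$ lies in the image of $X'$, we have $|aZ|\le|aX'|$. $\square$

\medskip
\textbf{Proposition A.2.} \emph{A surjection between finitely generated modules of the same rank over a principal ideal domain is surjective on torsion submodules.}
\medskip

\emph{Proof.} The kernel is torsion, so every preimage of a torsion element is torsion. $\square$
\medskip

The last fact is a version, for lattices with no preferred basis, of the bound of Gabber used in \cite{So} and \cite{ABFG}.

\medskip
\textbf{Proposition A.3.} \emph{Let $\Lambda$ be a lattice of rank at most $\rho$ in a normed real vector space, all of whose nonzero elements have norm at least $1$. If $\Lambda'\subset\Lambda$ is generated by elements of norm at most $B$, then $|(\Lambda/\Lambda')_{\tors}|\le(1+\rho B)^\rho$.}
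\medskip

\emph{Proof.} Let $W$ be the real span of $\Lambda'$, of dimension $t\le\rho$. Choose a basis of $W$ among the given generators. Reducing modulo this basis, we can represent every torsion class by a point of $\Lambda\cap W$ of norm at most $tB/2$. The open balls in $W$ of radius $\frac12$ about these points are disjoint, and they lie in the ball of radius $(tB+1)/2$. Comparing volumes shows that there are at most $(1+tB)^t$ of them. $\square$

\begin{thebibliography}{LLMSU}

\bibitem[ABFG]{ABFG} M. Abert, N. Bergeron, M. Fr\k{a}czyk and D. Gaboriau, \emph{On homology torsion growth}, J. Eur. Math. Soc. (2025); arXiv:2106.13051.

\bibitem[AGMY]{AGMY} A. Ash, P. Gunnells, M. McConnell and D. Yasaki, \emph{On the growth of torsion in the cohomology of arithmetic groups}, J. Inst. Math. Jussieu \textbf{19} (2020); arXiv:1608.05858.

\bibitem[BV]{BV} N. Bergeron and A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013); arXiv:1004.1083.

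\bibitem[Be]{Be} T. Berland, \emph{Asymptotic behaviour of analytic torsion and cohomological torsion for $\Q$-rank $1$ arithmetic groups}, arXiv:2604.22711.

\bibitem[Bi]{Bi} R. Bieri, \emph{Homological dimension of discrete groups}, second edition, Queen Mary College Mathematics Notes, 1981.

\bibitem[Bj]{Bj} A. Bj\"orner, \emph{Some combinatorial and algebraic properties of Coxeter complexes and Tits buildings}, Adv. Math. \textbf{52} (1984).

\bibitem[Bo]{Bo} A. Borel, \emph{Linear algebraic groups}, second edition, Springer, 1991.

\bibitem[BS]{BS} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973).

\bibitem[Ha1]{Ha1} J. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. \textbf{121} (1985).

\bibitem[Ha2]{Ha2} J. Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. \textbf{84} (1986).

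\bibitem[Ja]{Ja} J. C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[LLMSU]{LLMSU} K. Li, C. L\"oh, M. Moraschini, R. Sauer and M. Uschold, \emph{The algebraic cheap rebuilding property}, arXiv:2409.05774.

\bibitem[MM]{MM} S. Marshall and W. M\"uller, \emph{On the torsion in the cohomology of arithmetic hyperbolic $3$-manifolds}, Duke Math. J. \textbf{162} (2013).

\bibitem[MP]{MP} W. M\"uller and J. Pfaff, \emph{On the growth of torsion in the cohomology of arithmetic groups}, Math. Ann. \textbf{359} (2014); arXiv:1302.0742.

\bibitem[MR]{MR} W. M\"uller and F. Rochon, \emph{On the growth of torsion in the cohomology of some arithmetic groups of $\Q$-rank one}, arXiv:2401.14205.

\bibitem[PR]{PR} J. Pfaff and J. Raimbault, \emph{The torsion in symmetric powers on congruence subgroups of Bianchi groups}, Trans. Amer. Math. Soc. \textbf{373} (2020); arXiv:1503.04785.

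\bibitem[Sc]{Sc} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015).

\bibitem[So]{So} C. Soul\'e, \emph{Perfect forms and the Vandiver conjecture}, J. Reine Angew. Math. \textbf{517} (1999).

\end{thebibliography}

\end{document}
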